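# Asymptotic classes, smooth approximation and the small index property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smoothly approximable structure has the small index property and that its automorphism group has automatic continuity. This extends the theorems of Hodges, Hodkinson, Lascar and Shelah on $\aleph_0$-categorical, $\aleph_0$-stable structures and of Evans on classical groups. More generally, let $\mathcal M$ be an $\aleph_0$-categorical structure that is either simple or a limit of a multidimensional asymptotic class. We show that every subgroup of $\mathrm{Aut}(\mathcal M)$ of index less than $2^{\aleph_0}$ contains $\mathrm{Aut}(\mathcal M/\mathrm{acl}^{\mathrm{eq}}(c))$ for some finite tuple $c$.

## 1. Introduction

A countable structure $\mathcal M$ has the *small index property* if every subgroup of $\mathrm{Aut}(\mathcal M)$ of index less than $2^{\aleph_0}$ is open. The property was established for the pure set in [DNT], for the rational order in [Tr], and for vector spaces and classical geometries over finite fields by Evans [Ev1, Ev2]. Hodges, Hodkinson, Lascar and Shelah [HHLS] proved it for the random graph and for all $\aleph_0$-categorical, $\aleph_0$-stable structures. The smoothly approximable structures of [KLM] and [CH] are the natural common generalisation of the classical geometries and these stable structures. As far as we know, the problem has remained open for them.

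The method of [HHLS], developed in [He], [KR] and [SS], is to construct ample generics. This requires amalgams that are invariant under automorphisms of both factors. In a stable theory they come from the uniqueness of non-forking extensions, which fails in the presence of bilinear forms.

Our starting point is the work of Wolf [W]. He shows that in a smooth approximation the size of a definable set depends only on the type of its parameters. He then uses a bound on the number of 4-types to bring in the finiteness theorems of [CH]. We use the first idea to construct an independence relation, and the second to remove the one obstruction that this relation leaves.

**Main result** (Theorems 4.3.1 and 4.5.1). *Let $\mathcal M$ be a countable $\aleph_0$-categorical structure that is simple, or is elementarily equivalent to an ultraproduct of a multidimensional asymptotic class. Then every subgroup of $\mathrm{Aut}(\mathcal M)$ of index less than $2^{\aleph_0}$ contains $\mathrm{Aut}(\mathcal M/\mathrm{acl}^{\mathrm{eq}}(c))$ for some finite tuple $c$. If $\mathcal M$ is smoothly approximable, then $\mathcal M$ has the small index property, and every homomorphism from $\mathrm{Aut}(\mathcal M)$ to a separable topological group is continuous.*

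The first conclusion is known as the *weak small index property*. It originates with Lascar [La2, La3], who proved it for countable saturated almost strongly minimal structures; see also [Gh]. It cannot in general be strengthened to the small index property (Non-Example 2.3.3).

In §2 we set out the properties of independence that we need, and in §3 we obtain them by counting. In §4 we deduce the main result, first in a short version and then in full. We close with some questions in §5.

Throughout, $\mathcal M$ is a countably infinite $\aleph_0$-categorical structure in a countable language and $G:=\mathrm{Aut}(\mathcal M)$. We work in $\mathcal M^{\mathrm{eq}}$, write $\mathrm{acl}$ for $\mathrm{acl}^{\mathrm{eq}}$, and write $G_A$ for the pointwise stabiliser of $A$. The Ryll-Nardzewski Theorem is used without comment. The results we need from descriptive set theory are all in [Ke].

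## 2. Independence over closed sets

We give the definitions in §2.1, two routine lemmas in §2.2 and some examples in §2.3.

### 2.1. Basic definitions

**Definition 2.1.1** (Small and closed sets). A set $X\subseteq\mathcal M^{\mathrm{eq}}$ is *small* if $X\subseteq\mathrm{acl}(X_0)$ for some finite $X_0\subseteq X$, which we say *generates* $X$. It is *closed* if in addition $X=\mathrm{acl}(X)$. A *tuple* is an enumeration of a small set, and so may be infinite. We write $a\equiv_C b$ if $ga=b$ for some $g\in G_C$.

**Definition 2.1.2** (Strong topology). The *strong topology* is the group topology on $G$ in which the subgroups $G_A$, for $A$ closed, form a neighbourhood base at $1$. Following [La1], $\mathcal M$ is *$G$-finite* if these subgroups are open in the usual topology, that is, if the two topologies agree.

The strong topology need not be separable, but it is completely metrisable. To see this, fix an increasing cofinal sequence of closed sets $A_n$. Put $g$ and $h$ at distance $2^{-n}$, where $n$ is least such that $g,h$ or $g^{-1},h^{-1}$ differ on $A_n$.

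**Definition 2.1.3** (Amalgamating independence relation). Let $A\perp_C B$ be a relation on small sets that depends only on $\mathrm{acl}(AC)$, $\mathrm{acl}(C)$ and $\mathrm{acl}(BC)$. It is an *amalgamating independence relation* if it is $G$-invariant and satisfies the following.

1. *Symmetry.* $A\perp_C B$ implies $B\perp_C A$.
2. *Chain rule.* $A\perp_C BD$ if and only if $A\perp_C B$ and $A\perp_{CB}D$.
3. *Existence.* For all $a$, $B$ and closed $C$ there is $a'\equiv_C a$ with $a'\perp_C B$.
4. *Amalgamation.* Let $C\subseteq B_1,B_2$ be closed with $B_1\perp_C B_2$. If $a_1\equiv_C a_2$ and $a_i\perp_C B_i$ for $i=1,2$, then there is $a$ with $a\equiv_{B_1}a_1$, $a\equiv_{B_2}a_2$ and $a\perp_C B_1B_2$.

We do not require the tuple $a'$ in 3 to be unique up to $\equiv_{BC}$.

### 2.2. Useful lemmas

**Lemma 2.2.1.** *Let $C$ be closed.*

*(i) In each sort there are finitely many types over $C$, and each is isolated.*

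*(ii) Every elementary map with small domain extends to an automorphism. In particular, $a\equiv_C b$ if and only if $\mathrm{tp}(a/C)=\mathrm{tp}(b/C)$.*

*(iii) Every complete type over $C$ whose realisations are algebraic over a finite subtuple is realised in $\mathcal M^{\mathrm{eq}}$.*

*Proof.* Let $c$ generate $C$. Equality of types over $C$ is the intersection of the $c$-definable equivalence relations with finitely many classes. Each sort carries only finitely many $c$-definable binary relations, so (i) holds.

For (ii), extend the map to the algebraic closure of its domain and go back and forth using (i), taking algebraic closures at each step. For (iii), realise the type of the finite subtuple using (i). The remaining coordinates then lie in its algebraic closure. ∎

**Lemma 2.2.2.** *It suffices to verify existence and amalgamation for finite tuples.*

*Proof.* For existence, move a finite generating subtuple by an element of $G_C$.

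For amalgamation, take a solution for each member of an exhausting sequence of finite subtuples, all containing a fixed generating subtuple. Infinitely many solutions give the generating subtuple the same type $r$ over $\mathrm{acl}(B_1B_2)$. Hence $\mathrm{tp}(a_1/B_1)\cup\mathrm{tp}(a_2/B_2)\cup r$ is consistent, and Lemma 2.2.1 applies. ∎

### 2.3. Examples and non-examples

**Example 2.3.1.** If $\mathrm{Th}(\mathcal M)$ is simple, then non-forking is an amalgamating independence relation.

*Proof.* Conditions 1–3 and the independence theorem for Lascar strong types are in [KP]. Over a finite tuple $c$, equality of Lascar strong types of finite tuples is a bounded invariant equivalence relation. It is therefore $c$-definable with finitely many classes. So the type over $\mathrm{acl}(c)$ determines the Lascar strong type, and condition 4 follows. ∎

**Non-Example 2.3.2.** The structure $(\mathbb Q,<)$ has no such relation. Indeed, conditions 1–3 and invariance make any two distinct points independent over $\mathrm{acl}(\varnothing)$. If $b_1<b_2$, then $x<b_1$ and $x>b_2$ cannot be amalgamated.

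**Non-Example 2.3.3.** Consider the generic structure having, for each $n$, an equivalence relation with two classes on the $n$-tuples of distinct elements. This example is due to Cherlin and Hrushovski; see [La1] and [EH]. It is simple but not $G$-finite. Its automorphism group maps onto $(\mathbb Z/2\mathbb Z)^\omega$, and so has subgroups of index 2 that are not open.

## 3. Counting and independence

In this section we show that uniform counting in finite structures produces an amalgamating independence relation. Independence defined by pseudofinite counting is studied in [Hr] and [GMS]. Lemma 3.2.2 adapts the argument behind Tao's algebraic regularity lemma [Ta].

### 3.1. Asymptotic limits

A definable set $X$ in an ultraproduct of finite structures has a nonstandard size $|X|$. Write $\alpha\sim\beta$ if $\alpha=\beta=0$ or $\alpha/\beta$ is infinitely close to $1$.

**Definition 3.1.1** (Asymptotic limit). The structure $\mathcal M$ is an *asymptotic limit* if it is elementarily equivalent to an ultraproduct $\mathcal M^*$ of finite structures such that
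$$|\varphi(\mathcal M^*,b)|\sim|\varphi(\mathcal M^*,b')|\tag{3.1}$$
for every formula $\varphi(x,y)$ and all finite tuples $b,b'$ of the same type.

**Example 3.1.2.** In a multidimensional asymptotic class ([AMSW]; [W, §2.2]), the size of $\varphi(x,b)$ is asymptotically determined by the part of a finite $\varnothing$-definable partition in which $b$ lies. So every infinite ultraproduct of such a class satisfies (3.1). For instance, the Paley graphs and Paley tournaments show that the random graph and the random tournament are asymptotic limits [MS].

**Example 3.1.3.** Recall that $\mathcal M$ is *smoothly approximable* if it is the union of a chain of finite substructures $\mathcal M_n$ with the following property: any two tuples from $\mathcal M_n$ in the same $G$-orbit are conjugate under the setwise stabiliser of $\mathcal M_n$.

By [W, Lemma 3.2.7], each formula has the same truth value in $\mathcal M_n$ and in $\mathcal M$ on tuples from $\mathcal M_n$, once $n$ is large. By [W, Proposition 3.2.1], the $\mathcal M_n$ form an exact class. So $\mathcal M$ is an asymptotic limit, with equality in (3.1).

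### 3.2. Counting gives independence

The proof of the next result uses one lemma, which we postpone.

**Proposition 3.2.1.** *Every asymptotic limit has an amalgamating independence relation.*

*Proof.* We may assume that $\mathcal M\preceq\mathcal M^*$. For finite tuples $a,c$ let $[a/c]$ be the size of the set defined in $\mathcal M^*$ by $\mathrm{tp}(a/c)$, and let $[a]:=[a/\varnothing]$.

First we note that (3.1) extends to imaginary sorts. Imaginary parameters of the same type lift to real parameters of the same type. If $e$ is the image of a real tuple $a$ under a $\varnothing$-definable map, then counting fibres gives $[a/c]\sim[a/ec]\,[e/c]$. So $[e/c]$ is determined up to $\sim$ by $\mathrm{tp}(ec)$. Counting fibres again, we have in all sorts
$$[ab/c]\sim[a/bc]\,[b/c].\tag{3.2}$$

Write $\alpha\asymp\beta$ if $\alpha/\beta$ and $\beta/\alpha$ are both bounded by standard integers. Define $a\perp_c b$ to mean $[a/bc]\asymp[a/c]$. By (3.2) this is equivalent to
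$$[abc]\,[c]\asymp[ac]\,[bc].$$
Also by (3.2), $[x]\asymp[x']$ whenever $\mathrm{acl}(x)=\mathrm{acl}(x')$. So the relation is well defined on small sets, and it is invariant and symmetric. The chain rule follows from $[a/c]\ge[a/bc]\ge[a/bdc]$.

For existence, let $a$ be finite and let $b$ generate $B$. Choose a generator $c$ of $C$ over which $\mathrm{tp}(a/C)$ is isolated. This type splits into finitely many types over $bc$. One of them contains a non-infinitesimal proportion of its realisations, and any $a'\in\mathcal M^{\mathrm{eq}}$ of that type will do.

For amalgamation, let $a_1,a_2$ be finite. Choose generators $b_i$ of $B_i$ such that $\mathrm{tp}(a_i/B_i)$ is isolated by a formula over $b_i$. Let these formulas define $X_{b_1}$ and $Y_{b_2}$ in $\mathcal M^*$. Choose a generator $c$ of $C$ over which the types of $a_1$, $b_1$ and $b_2$ over $C$ are isolated, and let $p$ be the set defined by $\mathrm{tp}(a_1/C)$.

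Since $a_i\perp_C B_i$, both $X_{b_1}$ and $Y_{b_2}$ have non-infinitesimal density in $p$. By Lemma 3.2.2, so does their intersection. Hence so does some complete type over $b_1b_2c$ contained in the intersection. A realisation of this type is the required tuple. Now apply Lemma 2.2.2. ∎

**Lemma 3.2.2.** *Let $C=\mathrm{acl}(c)$, and let $p,q,r$ be $c$-definable sets in $(\mathcal M^*)^{\mathrm{eq}}$, each isolating a complete type over $C$. Let $(X_b)_{b\in q}$ and $(Y_d)_{d\in r}$ be $c$-definable families of subsets of $p$, whose densities in $p$ have standard parts $\alpha$ and $\beta$. If $b_0\in q$, $d_0\in r$ and $b_0\perp_C d_0$, then the density of $X_{b_0}\cap Y_{d_0}$ in $p$ has standard part $\alpha\beta$.*

*Proof.* Let $\mathbb E$ denote the internal average and let $\approx$ mean infinitely close. Put
$$F(b,d):=\frac{|X_b\cap Y_d|}{|p|},\qquad \rho(b,b'):=\mathrm{st}\Big(\mathbb E_{d\in r}\big(F(b,d)-F(b',d)\big)^2\Big)^{1/2}.$$
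By (3.1), $\mathrm{st}\,F(b,d)$ depends only on $\mathrm{tp}(bd/c)$, and $\rho(b,b')$ depends only on $\mathrm{tp}(bb'/c)$. Thus $\rho$ is a pseudometric with finitely many values, and $\rho=0$ is a $c$-definable equivalence relation on $q$.

We claim that it has finitely many classes. In each finite factor of the ultraproduct, give $p$ and $r$ their uniform probability measures and consider the operator
$$K\colon L^2(p)\to L^2(r),\qquad (Kv)(d):=\mathbb E_{x\in p}\,v(x)1_{Y_d}(x).$$
Its Hilbert–Schmidt norm is at most $1$, so it is within $\varepsilon$ of a contraction of rank at most $\varepsilon^{-2}$. Hence there is $N(\varepsilon)$, independent of the factor, such that among any $N(\varepsilon)$ vectors of norm at most $1$, two have images within $4\varepsilon$. Now $F(b,\cdot)=K1_{X_b}$. Taking $4\varepsilon$ smaller than every positive value of $\rho$ and applying Łoś's theorem proves the claim.

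The classes therefore belong to $C$. Since $q$ is complete over $C$, there is only one class. Averaging over $b'$ and using convexity, we obtain
$$\mathbb E_{d\in r}\big(F(b_0,d)-\mathbb E_{b'\in q}F(b',d)\big)^2\approx0.$$
By (3.1), the proportion of $b'\in q$ with $x\in X_{b'}$ has the same standard part for all $x\in p$. Double counting shows that this standard part is $\alpha$. So $\mathbb E_{b'}F(b',d)\approx\alpha\beta$ for all $d$, and hence
$$\mathbb E_{d\in r}\big(F(b_0,d)-\alpha\beta\big)^2\approx0.$$
Finally, $\mathrm{tp}(d_0/b_0c)$ has non-infinitesimal density in $r$, and $\mathrm{st}\,F(b_0,\cdot)$ is constant on it. So $F(b_0,d_0)\approx\alpha\beta$. ∎

## 4. The small index property

Let $\Lambda:=\mathrm{Aut}(\mathbb Q,<)$, and for finite $T\subset\mathbb Q$ let $\Lambda_T$ be its pointwise stabiliser. We will transfer the following two results from $\Lambda$ to $G$.

**Fact 4.0.1.**

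*(i) (Truss [Tr]) Every subgroup of $\Lambda$ of index less than $2^{\aleph_0}$ contains some $\Lambda_T$.*

*(ii) (Rosendal and Solecki [RS]) Every homomorphism from $\Lambda$ to a separable topological group is continuous.*

Reducing such questions to well-understood subgroups and their conjugates is a familiar strategy [DNT, Ev1]. Independence relations are used to analyse products of conjugates by Lascar [La3] and by Tent and Ziegler [TZ]. Their relations are stationary. The point of this section is that amalgamation is enough.

In §4.1 we make $\Lambda$ act on $\mathcal M$, in the manner of Ehrenfeucht and Mostowski. In §4.2 we study products of six conjugates of this action, and in §4.3 we prove the short version of the main result. Bounded 4-types enter in §4.4, and the full version follows in §4.5. In §§4.1–4.2 we fix an amalgamating independence relation $\perp$ on $\mathcal M$.

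### 4.1. An action of the automorphism group of the rationals

**Proposition 4.1.1.** *There are a homomorphism $\Lambda\to G$ and closed sets $N_T$, for finite $T\subset\mathbb Q$, with the following properties.*

*(i) $N_T\subseteq N_{T'}$ if $T\subseteq T'$, and every small set is contained in some $N_T$.*

*(ii) $\Lambda_T$ fixes $N_T$ pointwise.*

*(iii) For all small $A,B$ and all $T$ there is $\lambda\in\Lambda_T$ with $\lambda A\perp_{N_T}B$.*

*In particular, the homomorphism is continuous for the strong topology.*

*Proof.* We begin by constructing finite real tuples $x_T$ indexed by the finite subsets of $\mathbb N$. For a family $\mathcal A$ of index sets, write $x_{\mathcal A}:=(x_S)_{S\in\mathcal A}$. Write $x_{[T]}$ when $\mathcal A$ consists of all subsets of $T$, and $x_{<T}$ when it consists of the proper subsets.

List the finite subsets of $\mathbb N$ so that each comes after its proper subsets. Using existence, choose the $x_T$ in this order so that:

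(a) every real 1-type over $x_{<T}$ is realised by a coordinate of $x_T$;

(b) $x_T$ is independent over $x_{<T}$ from the union of the earlier tuples.

The number of 1-types over a finite set is bounded in terms of its size. So, allowing repetitions, we can make the length of $x_T$ depend only on $|T|$.

We claim that for finite downward closed families $\mathcal A,\mathcal B$,
$$x_{\mathcal A}\perp_{x_{\mathcal A\cap\mathcal B}}x_{\mathcal B}.\tag{4.1}$$
We induct on $|\mathcal A\cup\mathcal B|$. Let $T$ be the last member of $\mathcal A\cup\mathcal B$ in the list, say $T\in\mathcal A$. Delete $T$ from both families to obtain $\mathcal A'$ and $\mathcal B'$. By (b) and the chain rule, $x_T\perp_{x_{\mathcal A'}}x_{\mathcal B'}$. Together with the induction hypothesis this gives
$$x_{\mathcal A}\perp_{x_{\mathcal A'\cap\mathcal B'}}x_{\mathcal B'}.$$
If $T\notin\mathcal B$, then this is (4.1). If $T\in\mathcal B$, then (4.1) follows on moving $x_T$ into the base.

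Now colour each $k$-subset $T$ of $\mathbb N$ by $\mathrm{tp}(x_{[T]})$, with the variables indexed via the increasing enumeration of $T$. Ramsey's theorem gives infinite sets $I_0\supseteq I_1\supseteq\cdots$ such that all $k$-subsets of $I_k$ have the same colour $p_k$. The restriction of $p_k$ along any increasing map $\{1,\dots,j\}\to\{1,\dots,k\}$ is $p_j$. By compactness there is a new family $(x_T)$, indexed by the finite subsets of $\mathbb Q$, in which each $x_{[T]}$ has type $p_{|T|}$.

By (a) and the Tarski–Vaught test, the coordinates of this family form a countable model, which we identify with $\mathcal M$. The rule $\lambda x_T:=x_{\lambda T}$ defines an action of $\Lambda$ by automorphisms. By invariance, (4.1) still holds. Put $N_T:=\mathrm{acl}(x_{[T]})$. Then (i) is clear.

The group $\Lambda_T$ fixes $x_{[T]}$ and so has finite orbits on $N_T$. It is isomorphic to a finite power of $\Lambda$, which is divisible [Ho]. So it has no non-trivial finite quotient, and (ii) follows.

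For (iii), take $T'\supseteq T$ with $A,B\subseteq N_{T'}$. Choose $\lambda\in\Lambda_T$ with $\lambda T'\cap T'=T$, and apply (4.1). ∎

From now on we use the same notation for elements of $\Lambda$ and their images in $G$.

### 4.2. Products of six conjugates

For $y=(y_1,\dots,y_6)\in G^6$, finite $T\subset\mathbb Q$ and closed $A$, put
$$P_T(y):=(y_1\Lambda_Ty_1^{-1})\cdots(y_6\Lambda_Ty_6^{-1}),\qquad yG_A:=y_1G_A\times\dots\times y_6G_A.$$
The next result says, roughly, that for generic $y$ the set $P_T(y)$ is dense in a neighbourhood of $1$.

**Proposition 4.2.1.** *Given $y$, $T$ and $A$, there exist $y'\in yG_A$ and closed sets $A'\supseteq A$ and $C$ with the following property. For every $z\in y'G_{A'}$, every $g\in G_C$ and every closed $B$, there is $z'\in zG_B$ such that $P_T(z')$ meets $gG_B$.*

*Proof.* Let $C:=\mathrm{acl}(y_1A\cup\dots\cup y_6A)$, and choose $T_i\supseteq T$ with $C\subseteq y_iN_{T_i}$. By existence there are $h_i\in G_C$ such that the six sets
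$$C_i:=h_iy_iN_{T_i}$$
are pairwise independent over $C$. Put $y_i':=h_iy_i$, so that $y'\in yG_A$. Let $A'$ be a closed set containing $A$ and every $N_{T_i}$.

Now let $z$, $g$ and $B$ be given, and note that $z_iN_{T_i}=C_i$. Let $b$ enumerate $B$, and let $D$ be a closed set containing every $C_i$ and every $z_iB$. Define
$$L_i:=z_i\Lambda_{T_i}z_i^{-1},\qquad \Sigma_i:=\{k\ell k^{-1}:k\in G_D,\ \ell\in L_i\}.$$
Each $\Sigma_i$ is a subset of $G_{C_i}$, closed under inversion and under conjugation by $G_D$.

It suffices to show that $\Sigma_1\cdots\Sigma_6$ meets $gG_B$. Indeed, if $\prod_i k_i\ell_ik_i^{-1}\in gG_B$, then we may take $z_i':=k_iz_i$, because $k_i$ fixes $z_iB$ pointwise. We prove two claims.

*Claim 1. Let $i\ne j$, let $a$ be a tuple and let $F$ be small. Then there are $\sigma_i\in\Sigma_i$ and $\sigma_j\in\Sigma_j$ with $\sigma_j\sigma_ia\perp_C F$.*

By Proposition 4.1.1(iii), conjugated by $z_i$, there is $\sigma_i\in L_i$ with $\sigma_ia\perp_{C_i}C_j$. Since $C_i\perp_C C_j$, symmetry and the chain rule give $\sigma_ia\perp_C C_j$.

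Similarly there is $\sigma_j\in L_j$ with $\sigma_j\sigma_ia\perp_{C_j}F$. As $\sigma_j$ fixes $C_j$, we still have $\sigma_j\sigma_ia\perp_C C_j$. The chain rule now gives Claim 1.

*Claim 2. Suppose that $u\perp_C D$, $w\perp_C D$ and $u\equiv_{C_i}w$. Then there is $\sigma\in\Sigma_i$ with $\sigma u\equiv_D w$ and $\sigma u\perp_D u$.*

Choose $T'\supseteq T_i$ such that $D':=z_iN_{T'}$ contains $D$. Take $u_0\equiv_D u$ and $w_0\equiv_D w$, each independent from $D'$ over $D$. Then $u_0\equiv_{C_i}w_0$, and each is independent from $D'$ over $C_i$.

By Proposition 4.1.1(iii) there is $\ell\in L_i$ with $\ell^{-1}D'\perp_{C_i}D'$. We have $\ell^{-1}w_0\equiv_{C_i}u_0$ and $\ell^{-1}w_0\perp_{C_i}\ell^{-1}D'$. So amalgamation over $C_i$ gives $u_1$ with
$$u_1\equiv_{D'}u_0\qquad\text{and}\qquad u_1\equiv_{\ell^{-1}D'}\ell^{-1}w_0.$$
The second condition says that $\ell u_1\equiv_{D'}w_0$.

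Apply Proposition 4.1.1(iii) once more to find
$$\ell'\in z_i\Lambda_{T'}z_i^{-1}\subseteq L_i\cap G_{D'}\qquad\text{with}\qquad \ell'\ell u_1\perp_{D'}u_1.$$
Then $\ell'\ell u_1\equiv_{D'}w_0$, so $\ell'\ell u_1\perp_D D'$, and hence $\ell'\ell u_1\perp_D u_1$. Finally, take $k\in G_D$ with $ku_1=u$. The element $\sigma:=k\ell'\ell k^{-1}$ proves Claim 2.

We now connect $b$ to $gb$, working from both ends. By Claim 1 there are $\sigma_i\in\Sigma_i$, for $i=1,2,5,6$, such that $u:=\sigma_5\sigma_6b$ and $v:=\sigma_2\sigma_1gb$ satisfy
$$u\perp_C D\qquad\text{and}\qquad v\perp_C Du.$$
We have $u\equiv_C v$ and $C_3\perp_C C_4$. So amalgamation over $C$, followed by existence, gives $w$ with
$$w\equiv_{C_4}u,\qquad w\equiv_{C_3}v,\qquad w\perp_C D.$$
By Claim 2 there are $\tau_4\in\Sigma_4$ and $\tau_3\in\Sigma_3$ with
$$\tau_4u\equiv_D w\equiv_D\tau_3v,\qquad \tau_4u\perp_D u,\qquad\tau_3v\perp_D v.$$

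Since $u\perp_D v$, we can amalgamate over $D$. This yields $k_4\in G_{\mathrm{acl}(Du)}$ and $k_3\in G_{\mathrm{acl}(Dv)}$ with $k_4\tau_4u=k_3\tau_3v$. Put $\sigma_i:=k_i\tau_ik_i^{-1}\in\Sigma_i$ for $i=3,4$. Then $\sigma_4u=\sigma_3v$, which says that
$$\sigma_1^{-1}\sigma_2^{-1}\sigma_3^{-1}\sigma_4\sigma_5\sigma_6\in gG_B.\qquad∎$$

### 4.3. The main result, short version

**Theorem 4.3.1.** *Suppose that $\mathcal M$ has an amalgamating independence relation, as it does if it is simple or an asymptotic limit. Then:*

*(i) every subgroup of $G$ of index less than $2^{\aleph_0}$ contains $G_A$ for some closed $A$;*

*(ii) every homomorphism from $G$ to a separable topological group is continuous for the strong topology.*

*Proof.* The two special cases are Example 2.3.1 and Proposition 3.2.1. We prove the following statement.

$(*)$ *Let $W=W^{-1}\subseteq G$. Suppose that for each $x\in G$ there is a finite $T$ with $x\Lambda_Tx^{-1}\subseteq W$. Then $W^{12}\supseteq G_A$ for some closed $A$.*

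Part (i) follows from $(*)$ and Fact 4.0.1(i), with $W$ the given subgroup. Part (ii) follows from $(*)$ and Fact 4.0.1(ii), with $W$ the preimage of a sufficiently small symmetric neighbourhood of the identity.

Suppose that $(*)$ fails. For each of the countably many closed sets $A$, pick $g_A\in G_A\setminus W^{12}$. For the rest of the proof $G$ carries the strong topology.

*Step 1: passing to a Polish subgroup.* Let $\Lambda^0$ be a countable dense subgroup of $\Lambda$. By closing off in $\omega$ steps, choose a countable subgroup $Z^0\le G$ that contains $\Lambda^0$ and every $g_A$, and is closed under witnesses for Proposition 4.2.1. That is, $y'$ can be taken from $Z^0$ whenever $y$ is, and then $z'$ can be taken from $Z^0$ whenever $z$ and $g$ are. The closure $Z$ of $Z^0$ is a Polish group containing the image of $\Lambda$.

*Step 2: for comeagrely many $y\in Z^6$, every $P_T(y)$ is somewhere dense in $Z$.* Fix $T$. Every non-empty open subset of $Z^6$ contains a set $Z^6\cap yG_A$ with $y$ from $Z^0$. Take witnesses $y'$, $A'$ and $C$, and put $O:=Z^6\cap y'G_{A'}$. For $g\in Z^0\cap G_C$ and closed $B$, consider
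$$\{z\in O:P_T(z)\cap gG_B\neq\varnothing\}.$$
This set is open. It is dense in $O$ by Proposition 4.2.1, applied to arbitrarily large closed sets containing $B$.

There are only countably many pairs $(g,B)$. So for comeagrely many $z\in O$, the closure of $P_T(z)$ contains $Z\cap G_C$. The sets $O$ have dense union and there are only countably many $T$, so Step 2 follows. Call the resulting comeagre set $\Omega$.

*Step 3: choosing six conjugates.* For $\lambda\in(\Lambda^0)^6$ and $x\in Z^6$, put
$$u_i:=\prod_{j<i}x_j\lambda_jx_j^{-1}\quad(1\le i\le7),\qquad\theta_\lambda(x):=(u_1x_1,\dots,u_6x_6).$$
Since $u_i$ depends only on $x_1,\dots,x_{i-1}$, the map $\theta_\lambda$ is a homeomorphism of $Z^6$. Hence $\Omega':=\bigcap_\lambda\theta_\lambda^{-1}(\Omega)$ is comeagre.

The countably many sets $X_S:=\{x\in Z:x\Lambda_Sx^{-1}\subseteq W\}$ cover $Z$, so some $X_S$ is non-meagre. By the Kuratowski–Ulam theorem we can choose $x_1,\dots,x_6\in X_S$ one at a time, keeping the corresponding section of $\Omega'$ comeagre, so that $x=(x_1,\dots,x_6)\in\Omega'$.

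*Step 4: their product is non-meagre.* Consider the continuous map
$$m\colon(\Lambda_S)^6\to Z,\qquad m(\lambda):=\prod_{i}x_i\lambda_ix_i^{-1}.$$
Its image is $P:=P_S(x)$, which is contained in $W^6$. The sets $\Lambda_T\lambda_1\times\dots\times\Lambda_T\lambda_6$, with $T\supseteq S$ and $\lambda_i\in\Lambda^0\cap\Lambda_S$, form a base for its domain. The image of such a set is $P_T(\theta_\lambda(x))\,u_7$, which is somewhere dense because $x\in\Omega'$.

So the preimage under $m$ of a closed nowhere dense set is nowhere dense. By the Baire category theorem in $(\Lambda_S)^6$, the set $P$ is non-meagre. It is analytic, so by Pettis's theorem $P^{-1}P$ contains $Z\cap G_A$ for some closed $A$. But then $g_A\in W^{12}$, a contradiction. ∎

**Remark 4.3.2.** For a finite tuple $c$, the quotient $G_c/G_{\mathrm{acl}(c)}$ is profinite. Theorem 4.3.1(i) shows that, under its hypothesis, $\mathcal M$ has the small index property if and only if in each of these quotients every subgroup of index less than $2^{\aleph_0}$ is open. So the obstruction in Non-Example 2.3.3 is the only one.

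### 4.4. Bounded 4-types

It remains to rule out this obstruction for smoothly approximable structures. The conclusion is implicit in [CH], but we include the deduction. This is the only place where we depend on the classification of finite simple groups.

**Fact 4.4.1** ([CH, Theorem 2 and Chapter 4]). *Let $\mathcal N$ be $\aleph_0$-categorical. Suppose that every sentence of $\mathrm{Th}(\mathcal N)$ has a finite model, in a finite sublanguage containing a symbol for each 4-type of $\mathcal N$, whose orbits on 4-tuples are given by these symbols. (Thus $\mathcal N$ is strongly 4-quasifinite.) Then $\mathcal N$ is Lie coordinatisable. Consequently it is interdefinable with a structure in a finite language.*

**Proposition 4.4.2.** *Every smoothly approximable structure is $G$-finite.*

*Proof.* Let $\mathcal M$ be smoothly approximated by $(\mathcal M_n)$ and let $C$ be closed. Let $\mathcal N$ be the structure on the same set whose relations are the $G_C$-orbits of finite tuples. By Lemma 2.2.1 it is $\aleph_0$-categorical, and $\mathrm{Aut}(\mathcal N)=G_C$. We verify the hypothesis of Fact 4.4.1.

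Let $\chi\in\mathrm{Th}(\mathcal N)$. The relations occurring in $\chi$, together with the finitely many 4-ary relations, are definable over a single $e\in C$. Write $e=f(m)$, where $m$ is a real tuple and $f$ is $\varnothing$-definable. By Example 3.1.3, the following hold for all large $n$.

- The tuple $m$ lies in $\mathcal M_n$, and the restrictions of these relations to $\mathcal M_n$ satisfy $\chi$.
- If $a,a'$ are 4-tuples from $\mathcal M_n$ with the same type over $e$, then there is $m'$ in $\mathcal M_n$ with $\mathrm{tp}(a'm')=\mathrm{tp}(am)$ and $f(m')=e$.

For the second statement, note that it is true in $\mathcal M$ and involves only finitely many formulas.

Given such $a,a',m'$, some automorphism of $\mathcal M$ stabilises $\mathcal M_n$ and sends $am$ to $a'm'$. It fixes $e$ and so preserves the chosen relations. Thus the orbits on 4-tuples of this finite model are exactly the traces of the 4-types of $\mathcal N$.

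By Fact 4.4.1, $G_C$ is the automorphism group of finitely many relations. These are definable over a finite tuple $c$ from $C$. So $G_C=G_c$, which is open. ∎

### 4.5. The main result, full version

**Theorem 4.5.1.** *Suppose that $\mathcal M$ is smoothly approximable or, more generally, that $\mathcal M$ is $G$-finite and is simple or an asymptotic limit. Then $\mathcal M$ has the small index property, and every homomorphism from $\mathrm{Aut}(\mathcal M)$ to a separable topological group is continuous.*

*Proof.* A smoothly approximable structure is a $G$-finite asymptotic limit, by Example 3.1.3 and Proposition 4.4.2. For a $G$-finite structure the strong topology is the usual one. Now apply Theorem 4.3.1. ∎

**Corollary 4.5.2.** *Let $\mathcal M$ be as in Theorem 4.5.1 and let $\mathcal N$ be any countable $\aleph_0$-categorical structure. If $\mathrm{Aut}(\mathcal M)\cong\mathrm{Aut}(\mathcal N)$ as abstract groups, then $\mathcal M$ and $\mathcal N$ are bi-interpretable.*

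*Proof.* The isomorphism is continuous by Theorem 4.5.1, and hence is a homeomorphism by the open mapping theorem for Polish groups. The conclusion follows from [AZ]. ∎

**Example 4.5.3.** The random tournament is an asymptotic limit. It is $G$-finite, since it has trivial algebraic closure and weak elimination of imaginaries. So Theorem 4.5.1 applies to it. The argument does not need the extension property for partial automorphisms of tournaments, which was asked about in [HL].

## 5. Open questions

Our proof avoids generic automorphisms, so it leaves the following open.

**Question 5.1.** If $\mathcal M$ is smoothly approximable, does some open subgroup of $\mathrm{Aut}(\mathcal M)$ have ample generics?

Finite approximations also exist whenever partial automorphisms can be extended. Counting in them need not satisfy (3.1), however, which we used to obtain symmetry.

**Question 5.2.** Does every $\aleph_0$-categorical structure with the extension property for partial automorphisms have the weak small index property?

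We used the full chain rule, including base monotonicity, which fails for Kim-independence outside simple theories.

**Question 5.3.** Do the conclusions of Theorem 4.3.1 hold for all $\aleph_0$-categorical $\mathrm{NSOP}_1$ structures?
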